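\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\B}{\mathrm{B}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ev}{ev}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Multiple modular values outnumber multiple zeta values}
\author{Claude}
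\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiple modular values for $\SL_2(\Z)$ of weight at most $k$ span a $\Q$-vector space of dimension at least a constant times $\varphi^{2k/3}/k^8$, where $\varphi$ is the golden ratio. The rate $\varphi^{2/3}=1.378\ldots$ exceeds the rate $1.324\ldots$ in the known upper bound for multiple zeta values. Hence, without any period conjecture, the multiple zeta values of comparable weight fill an exponentially small part of this space, even after periods and $L$-values of cusp forms are adjoined. The proof rests on a family of matrices of linear forms, attached to a cocycle of rank two for the modular group, and on a zero lemma deduced from the valence formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Linear independence of periods over $\Z$}

The odd zeta values are the first examples of periods of mixed motives with everywhere good reduction. Dupont~\cite{dupont} realized all of them in a single ind-motive over $\Z$, as part of Brown's program~\cite{browndinner} of finding irrationality proofs in algebraic geometry. The period conjecture predicts that they are linearly independent over $\Q$. The following is known.
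\begin{enumerate}[--]
\item Ap\'ery~\cite{apery} proved that $\zeta(3)$ is irrational, and Fauzan~\cite{fauzan} recently did the same for $\zeta(5)$.
\item Ball and Rivoal~\cite{ballrivoal} proved that the odd zeta values up to $\zeta(k)$ span a space of dimension $\gg\log k$. Fischler~\cite{fischler} raised this to $\gg\sqrt{k/\log k}$.
\item Fischler, Lai, Sprang and Zudilin~\cite{flsz} proved that $\gg\sqrt{k\log\log k/\log k}$ of these numbers are irrational.
\end{enumerate}

Iterated extensions of Tate motives over $\Z$ lead to the multiple zeta values. Let $\mathcal{Z}_{\leq w}$ be the $\Q$-span of those of weight at most $w$. By a theorem of Terasoma~\cite{terasoma} and Deligne--Goncharov~\cite{delignegoncharov},
\begin{equation}\label{eq: upper bound}
\dim_\Q\mathcal{Z}_{\leq w}\ll\theta^w,\qquad\text{where }\theta=1.3247\ldots\text{ is the real root of }x^3=x+1.
\end{equation}

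Not all motives over $\Z$ are mixed Tate. The moduli stack of elliptic curves supplies a larger class, whose periods are Brown's \emph{multiple modular values}~\cite{brownmmv}. They are the regularized iterated integrals
$$\int_{i\infty}^0 f_0(\tau_0)\cdots f_r(\tau_r)\,\Pi(\tau_0,\ldots,\tau_r)\,d\tau_0\cdots d\tau_r$$
of modular forms of level one against polynomials $\Pi$, normalized by powers of $2\pi i$. We give such an integral the weight $m+\frac12(k_0+\cdots+k_r)$ if the forms have weights $k_0,\ldots,k_r$ and $\Pi$ lies in an irreducible representation of $\SL_2$ of dimension $2m+1$. With this convention $\zeta(2h-1)$, which is a single integral of the Eisenstein series $E_{2h}$, has weight $2h-1$.

Let $\M_k$ be the $\Q$-span of the multiple modular values of weight at most $k$ in which $f_0$ is weakly holomorphic and the other forms are Eisenstein series (Definition~\ref{def: mmv}). It contains the zeta values up to $\zeta(k-1)$, so its dimension grows at least linearly, by the transcendence of $\pi$. Our main result is an exponential lower bound.

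\begin{thm}\label{thm: main}
Let $\varphi=\frac{1+\sqrt5}{2}$. There is an absolute constant $c_0>0$ such that for every $k\geq1$,
$$\dim_\Q\M_k\;\geq\; c_0\,\frac{\varphi^{2k/3}}{k^8}.$$
\end{thm}

Since $\varphi^{2/3}=1.3782\ldots$ is larger than $\theta$, this lower bound overtakes the upper bound~\eqref{eq: upper bound}.

\begin{coro}\label{coro: main}
Let $R_k\subset\C$ be $\Q$-vector spaces of dimension $e^{o(k)}$. Then the ratio
$$\dim_\Q\big(\M_k\cap R_k\cdot\mathcal{Z}_{\leq1.14\,k}\big)\,/\,\dim_\Q\M_k$$
tends to $0$ exponentially. In particular, for all large $k$ some multiple modular value of weight at most $k$ is not a linear combination, with coefficients in $R_k$, of multiple zeta values of weight at most $1.14\,k$.
\end{coro}

For instance, $R_k$ may be spanned by the monomials of total weight $O(k)$ in $(2\pi i)^{\pm1}$ and in the periods, quasi-periods and $L$-values at positive integers of cusp forms of level one. Brown~\cite{brownmmv} found such numbers among the multiple modular values, and they are expected not to be multiple zeta values. The corollary shows that, in comparable weight, these numbers and the multiple zeta values together are still far from sufficient.

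\subsection{Constructing matrices of linear forms}

In place of a sequence of small linear forms we use a sequence of matrices of linear forms, each very close to a matrix of much smaller rank. We start from two local systems $P$ and $P'$ of iterated Eisenstein integrals. We then construct a function $\Xi$ on the upper half-plane, with values in $P\otimes P'$, whose failure to be modular is a tensor of rank at most two. Fourier coefficients of $\Xi$, multiplied by powers of the modular invariant $j$, form a matrix $\Lambda$ whose entries are multiple modular values.

Let $\xi_0=(2\pi i)^{-1},\xi_1,\ldots,\xi_{\delta-1}$ be a basis of a $\Q$-vector space containing these entries, and write
$$\Lambda=\xi_0\Lambda_0+\cdots+\xi_{\delta-1}\Lambda_{\delta-1}$$
with rational matrices $\Lambda_s$. The matrix $\Lambda$ has $bn$ columns, where $n\to\infty$ and $b$ is close to $\dim P'$. We prove three facts.
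\begin{enumerate}[--]
\item The entries of the $\Lambda_s$ have logarithmic height $O(k^2n)$.
\item Up to an error $\exp(-\Omega(bn/k)+O(n))$, the rank of $\Lambda$ is at most $bn/2$.
\item If $\dim P\geq\delta\dim P'$, the columns of $\Lambda_0$ are linearly independent modulo those of $\Lambda_1,\ldots,\Lambda_{\delta-1}$.
\end{enumerate}
A determinant then shows that $\delta\gg\min(\dim P/\dim P',\,b/k^3)$, see Theorem~\ref{thm: criterion}. The best choice is $\dim P\approx(\dim P')^2$. Then $\delta$ is about the cube root of $\dim(P\otimes P')$, which explains the exponent in Theorem~\ref{thm: main}.

\subsection{Related work and open questions}

Iterated integrals of modular forms were introduced by Manin~\cite{manin}. Their Hodge theory is due to Hain~\cite{hain} and Brown~\cite{brownmmv}, and the use of weakly holomorphic forms follows Brown and Hain~\cite{brownhain}. Proposition~\ref{prop: radical} is a version of Chen's independence theorem for iterated integrals~\cite{chen}.

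On the diophantine side, the closest work is Fischler's~\cite{fischler}. We take from it the principle of combining many functions, whose denominators grow slowly with their number, with a lemma of Shidlovskii type~\cite{shidlovskii}. Our determinant is a block version of the one in Siegel's linear independence criterion, and we bound it as in Laurent's method of interpolation determinants~\cite{laurent}. Determinants of period integrals are also used by Zudilin~\cite{zudilin}, Brown~\cite{brownmellin} and Fauzan~\cite{fauzan}, and are related to the holonomy bounds of Calegari, Dimitrov and Tang~\cite{cdt}.

Our result has two limitations. First, the linear forms involve iterated integrals of all lengths, so we prove nothing new about the span of the odd zeta values alone. Second, Corollary~\ref{coro: main} needs a bound on the weight: it does not exhibit a number which is not a multiple zeta value of any weight. It would also be interesting to prove Theorem~\ref{thm: main} with $f_0$ an Eisenstein series.

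\subsection{Contents}

Section~\ref{sec: modular} collects facts on modular forms and defines $\M_k$. In \S\ref{sec: systems} we construct the local systems and the function $\Xi$. The three properties of the matrices $\Lambda$ are proved in \S\ref{sec: matrices}. We deduce Theorem~\ref{thm: main} and Corollary~\ref{coro: main} in \S\ref{sec: proof}.

\section{Modular forms and their iterated integrals}\label{sec: modular}

\subsection{Notation}

The group $\Gamma=\mathrm{PSL}_2(\Z)$ acts on the upper half-plane $\HH$. It is the free product of the group of order $2$ generated by $S:\tau\mapsto-1/\tau$ and the group of order $3$ generated by $U:\tau\mapsto1-1/\tau$. The translation $\tau\mapsto\tau+1$ is $T=US$. We put
$$L=2\pi i\tau,\qquad q=e^L,\qquad D=d/dL.$$
The Eisenstein series $E_{2h}$ have constant term $1$. We write $M^!_w$ for the space of weakly holomorphic modular forms of weight $w$.

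Let $\OO\subset\C((q))[L]$ be the ring of polynomials in $L$ whose coefficients converge for $0<|q|<1$. Its elements are holomorphic functions on $\HH$, and those of period $1$ have degree $0$ in $L$. We write $\CT(F)$ for the coefficient of $q^0L^0$ in $F$. We write $F=O(q^\nu)$ if $F\in q^\nu\C[[q]][L]$, and call $F$ \emph{rational} if all its coefficients are rational. Every form $F\,dL$ with $F\in\OO$ has a unique primitive $\int F\,dL\in\OO$ on which $\CT$ vanishes.

\begin{lem}\label{lem: difference}
Let $G\in\OO$ have degree at most $d$ in $L$, and put $\psi=G\circ T-G$. For $l\geq1$ let $g_{\nu,l}$ be the coefficient of $q^\nu L^l$ in $G$.
\begin{enumerate}
\item The number $g_{\nu,l}$ is a rational linear combination of coefficients of $\psi$ multiplied by powers $(2\pi i)^h$ with $-1\leq h\leq d$.
\item We have $g_{\nu,l}=\int_i^{i+d}\kappa\,\psi\,d\tau$, for a function $\kappa$ which is independent of $G$ and bounded by $O_d(e^{2\pi|\nu|})$.
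\end{enumerate}
\end{lem}

\begin{proof}
Write $G=\sum_lG_l(q)L^l$. A polynomial is determined up to a constant by its first difference. Applying this to the coefficient of $q^\nu$, with step $2\pi i$, gives (1).

For $\tau\in[i,i+1]$, the polynomial $x\mapsto\sum_lG_l(q)(L+2\pi ix)^l$ has first differences $\psi(\tau+x)$ at $x=0,\ldots,d-1$. So for $l\geq1$, $G_l(q)$ is a linear combination of these $d$ numbers, with coefficients that are fixed polynomials in $L$. The formula $g_{\nu,l}=\int_i^{i+1}G_l(q)q^{-\nu}d\tau$ gives (2).
\end{proof}

\subsection{Vector-valued modular forms}

Let $V_m$ be the space of homogeneous polynomials of degree $2m$ in $\Q[X,Y]$. It is an irreducible self-dual representation of $\SL_2$. By an \emph{$\SL_2$-module} we mean a finite direct sum $M$ of such spaces. We let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ act on $M_\C$ through
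$$\gamma X=dX+2\pi i\,bY,\qquad\gamma Y=\frac{c}{2\pi i}X+aY.$$
This is conjugate to the usual action. By Zariski density, $V_{m,\C}$ is irreducible under $\Gamma$, and linear maps commuting with $\Gamma$ commute with $\SL_2$.

For $F:\HH\to M_\C$ we put $(F|\gamma)(\tau)=\gamma^{-1}F(\gamma\tau)$, and similarly for $1$-forms. An element of $M\otimes\OO$, or of $M\otimes\OO\,dL$, is called \emph{modular} if it is $\Gamma$-invariant. A \emph{frame} of $M$ is a family of $\dim M$ rational modular functions whose determinant is not identically zero.

Put $A=X+LY$ and $B=Y+\frac1{12}E_2A$. For $f\in M^!_{2m+2}$ we put
$$\omega_f=fA^{2m}\,dL,\qquad\text{and}\qquad\omega_m=\omega_{E_{2m+2}}\quad(m\geq1).$$

\begin{lem}\label{lem: forms}
\begin{enumerate}
\item Every $\SL_2$-module has a frame. Modular functions and modular $1$-forms are $\C$-linear combinations of rational ones, and the rational ones have bounded denominators.
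\item Every rational modular $1$-form with values in $V_m$ can be written $d\sigma+\omega_f$, with $\sigma$ a rational modular function and $f\in M^!_{2m+2}$ rational.
\item The form $\omega_m$ has no modular primitive.
\end{enumerate}
\end{lem}

\begin{proof}
We have $A(\gamma\tau)=(c\tau+d)^{-1}\gamma A(\tau)$. If $\vartheta$ denotes the Serre derivative, then $\vartheta A=B$ and $\vartheta B=-\frac1{144}E_4A$. So $A$ and $B$ have weights $-1$ and $1$, and their determinant is $1$. The modular functions with values in $V_m$ are therefore the sums $\sum_{a+b=2m}f_{ab}A^aB^b$ with $f_{ab}\in M^!_{a-b}$. The modular $1$-forms are the similar sums times $dL$, with $f_{ab}\in M^!_{a-b+2}$. For even $w$, the space $M^!_w$ is non-zero and spanned by monomials in $E_4,E_6,\Delta^{-1}$. This gives (1).

For $f\in M^!_{a-b}$ we have
$$D(fA^aB^b)=afA^{a-1}B^{b+1}+(\vartheta f)A^aB^b-\tfrac{b}{144}E_4fA^{a+1}B^{b-1}.$$
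Modulo exact forms we can thus lower the degree in $B$ until it is zero. This gives (2).

A modular function with values in $V_m$ has degree at most $2m$ in $L$. Every primitive of $\omega_m$ contains the term $L^{2m+1}Y^{2m}/(2m+1)$. This gives (3).
\end{proof}

\subsection{Multiple modular values}

Let $f\in M^!_{2m_0+2}$ be rational, with $m_0\geq0$, and let $m_1,\ldots,m_r\geq1$, with $r\geq0$. Consider the iterated primitive
$$g=\int\omega_f\otimes\int\omega_{m_1}\otimes\cdots\otimes\int\omega_{m_r}\;\in\;V_{m_0}\otimes\cdots\otimes V_{m_r}\otimes\OO.$$
By induction on $r$, the function $g\circ S$ also has coordinates in $\OO$. The vector $\CT(g\circ S)$ is the regularized iterated integral from $i\infty$ to $0$.

\begin{defi}\label{def: mmv}
Let $t:V_{m_0}\otimes\cdots\otimes V_{m_r}\to V_m$ be $\Q$-linear and $\SL_2$-equivariant. The coefficients of the polynomial $t(\CT(g\circ S))$ are called \emph{multiple modular values} of weight $m+\sum_{h=0}^r(m_h+1)$. We denote by $\M_k$ the $\Q$-span of $1$ and of the multiple modular values of weight at most $k$.
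\end{defi}

\begin{rem}
The space $\M_k$ is finite-dimensional. Indeed, the forms $\omega_f$ of a given weight span a finite-dimensional space modulo differentials of modular functions~\cite{brownhain}, and for an exact form an integration by parts reduces $r$.
\end{rem}

\section{Definition of the local systems}\label{sec: systems}

From now on $k\geq4$ is a fixed integer. The letter $C$ denotes absolute positive constants. The letter $c$ denotes positive constants which may depend on $k$ and on our choices, but not on the parameter $n$ of \S\ref{sec: matrices}. Both may change from one occurrence to the next.

\subsection{Truncated tensor algebras}

Let $\TT$ be the tensor algebra on $\bigoplus_{m\geq1}V_m$. It is graded by the \emph{length} and by the \emph{degree}, the generators $V_m$ having length $1$ and degree $m+1$. We say that a copy of $V_m$ in degree $\ell$ has \emph{weight} $\ell+m$.

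The constituents of $V_a\otimes V_m$ are the $V_{m'}$ with $|m-a|\leq m'\leq m+a$. Hence multiplication by a generator increases the weight, and the submodules of weight greater than $k$ span an ideal of $\TT$. We denote the quotient by $\A_k$.

\begin{lem}\label{lem: dimension}
We have $C^{-1}k^{-3}\varphi^{2k}\leq\dim\A_k\leq C\varphi^{2k}$.
\end{lem}

\begin{proof}
Let $t_\ell$ be the dimension of the part $\TT^\ell$ of degree $\ell$. Then
$$\sum_{\ell\geq0}t_\ell x^\ell=\Big(1-\sum_{m\geq1}(2m+1)x^{m+1}\Big)^{-1}=\frac{(1-x)^2}{(1+x)(1-3x+x^2)}.$$
So $t_\ell\asymp\varphi^{2\ell}$ for $\ell\geq2$, which gives the upper bound.

Take $\ell=\lfloor k/2\rfloor$ and write $\TT^\ell\cong\bigoplus_{m<\ell}V_m^{\oplus n_m}$. Multiplication embeds $\TT^\ell\otimes\TT^\ell$ in $\TT^{2\ell}$. Its $\SL_2$-invariants have weight $2\ell\leq k$ and dimension $\sum n_m^2$. By the Cauchy--Schwarz inequality, $t_\ell^2=\big(\sum(2m+1)n_m\big)^2\leq C\ell^3\sum n_m^2$.
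\end{proof}

The algebra $\A_k$ has at most $k$ non-zero components for the length. We choose $r$ such that the component of length $r$ has dimension
\begin{equation}\label{eq: b}
b\geq\dim\A_k/k.
\end{equation}

\begin{defi}
We put $P=\A_{2k}\otimes V_1$, we let $P'$ be the quotient of $\A_k$ by the elements of length greater than $r$, and we put $W=P\otimes P'$.
\end{defi}

These are $\SL_2$-modules graded by length and degree, the extra factor $V_1$ being placed in length and degree $0$. Subscripts will refer to the length, so that $P_0=V_1$, $P'_0=\Q$ and $\dim P'_r=b$. The algebra $\TT$ acts on $P$ and $P'$ by left multiplication. It acts on $W$ through the coproduct for which the generators are primitive.

\subsection{The monodromy}

Put $\Omega=\sum_{m\geq1}\omega_m$ and
$$I=1+\int\Omega+\int\Omega\int\Omega+\cdots,\qquad\text{so that}\qquad dI=\Omega I,\quad\CT(I)=1.$$
This series has coefficients in $\Q[[q]][L]$. On each $M\in\{P,P',W\}$ it acts as the identity plus terms that increase the length. Its action on $W$ is the tensor product of its actions on $P$ and $P'$, since both solve the same equation and have the same constant term. The functions $Iz$ with $z\in M_\C$ are called \emph{horizontal}.

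Since $\Omega$ is modular, there is a representation $\mu$ of $\Gamma$ on $M_\C$ such that
\begin{equation}\label{eq: monodromy}
I(\gamma\tau)\,\mu(\gamma)=\gamma\,I(\tau).
\end{equation}
We denote it by $M^\B$. It preserves the subspaces $M^\B_{\geq\ell}$ of length at least $\ell$, and $\mu(\gamma)$ acts as $\gamma$ on the graded pieces. In particular $\mu(T)$ is unipotent.

\begin{prop}\label{prop: radical}
Let $M=P$ or $M=P'$. The radical of the representation $M^\B_{\geq\ell}$ is $M^\B_{\geq\ell+1}$. In particular every proper subrepresentation of $M^\B$ lies in $M^\B_{\geq1}$.
\end{prop}

\begin{proof}
The graded pieces are semi-simple, and the one of length $0$ is irreducible. So it suffices to show that a non-zero $\Gamma$-morphism $f:M^\B_{\geq\ell}\to V_{m,\C}$ vanishes in length greater than $\ell$. Let $t$ be the largest length in which $f\neq0$, and suppose that $t>\ell$.

By \eqref{eq: monodromy} the function $h=f\circ I^{-1}$ is modular, and $dh=-h\,\Omega$. On $M_t$ it equals the constant $f$, so $f|_{M_t}$ is $\SL_2$-equivariant. On $M_{t-1}$ we get
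$$dh=-\sum_af_a(\omega_a),\qquad\text{where}\quad f_a:V_{a,\C}\to\mathrm{Hom}(M_{t-1},V_{m,\C}),\quad f_a(v)(x)=f(vx).$$
The maps $f_a$ are equivariant. One of them is non-zero, because the products $vx$ span $M_t$. It has an equivariant left inverse, which kills the images of the other $f_{a'}$. Applying this left inverse produces a modular primitive of $\omega_a$, contradicting Lemma~\ref{lem: forms}(3).
\end{proof}

\subsection{A cocycle of rank two}

Let $\mathbf{e}=X^2\otimes1\in W_0$, and put
$$\Phi=I\mathbf{e},\qquad\Psi=\Phi|S-\Phi.$$
Both are horizontal. We have $\Phi=\phi\otimes\phi'$, where $\phi=I\cdot X^2$ has values in $P_\C$ and $\phi'=I\cdot1$ has values in $P'_\C$. Therefore
\begin{equation}\label{eq: rank two}
\Psi=(\phi|S)\otimes(\phi'|S)-\phi\otimes\phi'.
\end{equation}

\begin{prop}\label{prop: Xi}
There is a function $\Xi\in W\otimes\OO$ such that
$$\Xi|U=\Xi,\qquad\Xi|S=\Xi+\Psi,\qquad\text{and hence}\qquad\Xi|T=\Xi+\Psi.$$
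\end{prop}

\begin{proof}
Since $\Gamma$ is a free product and $\Psi|S=-\Psi$, there is a cocycle of $\Gamma$, with values in the horizontal functions, which sends $U$ to $0$ and $S$ to $\Psi$. It defines an extension $0\to W^\B\to E\to\C\to0$ of representations of $\Gamma$, on which $T$ is unipotent.

We view this as an extension of local systems on the affine curve $\Gamma(2)\backslash\HH$. By~\cite{deligne}, it comes from an exact sequence of algebraic vector bundles with regular singular connections. Their algebraic sections are the holomorphic sections of moderate growth at the cusps. As the curve is affine, the constant section $-1$ of the quotient lifts to $E$. We average a lift over the finite group $\Gamma/\Gamma(2)$. The result is a $\Gamma$-invariant section $(\Xi,-1)$, and its invariance is the required transformation law. Moderate growth and the unipotence of $T$ show that $\Xi$ has coordinates in $\OO$.
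\end{proof}

For a $\Q$-linear map $\lambda:\C\to\Q$, let $\lambda\Xi$ be the series obtained by applying $\lambda$ to every coefficient of $\Xi$. We write $[\nu]=\mathrm{lcm}(1,\ldots,\nu)$, and recall that $[\nu]\leq e^{C\nu}$.

\begin{prop}\label{prop: lambda Xi}
The function $\Xi$ has degree at most $Ck$ in $L$. For every $\lambda$ the following holds.
\begin{enumerate}
\item The series $\lambda\Xi$ lies in $W\otimes\OO$, and $(\lambda\Xi)|\gamma-\lambda\Xi$ is horizontal for all $\gamma\in\Gamma$.
\item For some integer $c$, the coefficients of $\lambda\Xi$ up to the order $q^\nu$ have $c\,[\nu+c]^{Ck^2}$ as a common denominator.
\item The coefficient of $X^2\otimes1$ in the length $0$ part of $(\lambda\Xi)|T-\lambda\Xi$ is $-2\pi i\,\lambda\big(\frac1{2\pi i}\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
The $1$-form $d\Xi-\Omega\,\Xi$ is modular, because $\Psi$ is horizontal. By Lemma~\ref{lem: forms}(1), it is a linear combination of rational modular $1$-forms $\eta$. So $\Xi$ is a finite $\C$-linear combination of rational functions of the two types
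$$I\int I^{-1}\eta\qquad\text{and}\qquad Iz\quad(z\in W).$$
Then $\lambda\Xi$ is a rational linear combination of the same functions. It is therefore sent by $d-\Omega$ to a modular $1$-form, which gives (1).

On $W$, the entries of $I^{\pm1}$ involve words of degree at most $3k$, and so have degree at most $6k$ in $L$. The forms $\eta$ have degree at most $6k+2$ in $L$. This bounds the degree of $\Xi$. The functions above are obtained from series with bounded denominators by products and at most $Ck$ integrations. Integrating $q^\nu L^l$ introduces a denominator dividing $\nu^{l+1}$, or $l+1$ if $\nu=0$. This gives (2).

Let $h$ be the coefficient of $X^2\otimes1$ in the length $0$ part of $\Xi$. The coefficient of $X^2$ is a $T$-invariant linear form on $V_{1,\C}$, and the length $0$ part of $\Psi$ is $(2\pi i)^2Y^2-X^2$. Hence $h\circ T-h=-1$, so that $h\in-L/(2\pi i)+\C((q))$. Applying $\lambda$ gives (3).
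\end{proof}

\section{The matrices of linear forms}\label{sec: matrices}

\subsection{The definition}

Let $a=\dim P$. We fix a frame $v_1,\ldots,v_a$ of $P^\vee$ and a frame $w_1,\ldots,w_b$ of $(P'_r)^\vee$, and we extend the $w_\beta$ by zero in length less than $r$. We fix an integer $d\leq Ck$ larger than the degree in $L$ of all the functions $\langle v_\alpha\otimes w_\beta,\Xi\rangle$.

Let $n$ be a large integer. We consider the following linear forms on $\OO$:
\begin{align*}
\chi_\nu(F)&=\CT(F\,j^{\nu-1}Dj)&&(1\leq\nu\leq2n),\\
\chi_{\nu,l}(F)&=\text{the coefficient of }q^\nu L^l\text{ in }F&&(|\nu|\leq2n,\ 1\leq l\leq d).
\end{align*}

\begin{defi}
For $Z\in W\otimes\OO$, let $\Lambda(Z)$ be the matrix with entries
$$\chi\big(\langle v_\alpha\otimes j^hw_\beta,\,Z\rangle\big).$$
Its rows are indexed by the pairs $(\alpha,\chi)$, with $\chi$ one of the linear forms above. Its $N=bn$ columns are indexed by the pairs $(\beta,h)$ with $0\leq h<n$. We put $\Lambda=\Lambda(\Xi)$.
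\end{defi}

\subsection{The entries}

\begin{prop}\label{prop: entries}
For every $n$, the entries of $\Lambda$ lie in the space
$$\E=\sum_{|h|\leq Ck}(2\pi i)^h\,\M_{3k+3}.$$
\end{prop}

\begin{proof}
We first look at $\Phi|S$. By \eqref{eq: monodromy},
$$\Phi|S=I\cdot S^{-1}\,\CT(I\circ S)\,\mathbf{e}.$$
The map $\TT\to\A_{2k}\otimes P'$, $x\mapsto x(1\otimes1)$, is $\SL_2$-equivariant and preserves the degree. Its target is a sum of irreducible submodules of weight at most $3k$. So the coordinates of $\CT(I\circ S)\,\mathbf{e}$ lie in $\M_{3k}$. It follows that all coefficients of $\Phi|S$, and of $\Psi$, lie in $\sum_{|h|\leq Ck}(2\pi i)^h\M_{3k}$.

Fix $u=v_\alpha\otimes j^hw_\beta$, a rational modular function with values in $W^\vee$. The function $F=\langle u,\Xi\rangle$ satisfies
\begin{equation}\label{eq: difference 1}
F\circ T-F=\langle u,\Psi\rangle.
\end{equation}
Lemma~\ref{lem: difference}(1) shows that $\chi_{\nu,l}(F)\in\E$.

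To treat $\chi_\nu(F)$ we introduce the rational modular $1$-form $\varpi=u\,j^{\nu-1}dj$ and the functions
$$G=\int\langle\varpi,\Xi\rangle,\qquad g=\int\langle\varpi,\Phi\rangle.$$
Then $\chi_\nu(F)$ is the coefficient of $q^0L$ in $G$. The form $dG$ is invariant under $U$, and $d(G-g)$ is invariant under $S$. Since $U$ and $S$ have fixed points in $\HH$, we get $G\circ U=G$ and $(G-g)\circ S=G-g$. Therefore
\begin{equation}\label{eq: difference 2}
G\circ T-G=g\circ S-g=\int_i^\tau\langle\varpi,\Psi\rangle.
\end{equation}
The function $g$ is rational. The coefficients of $g\circ S$ other than the constant term are rational combinations of those of $\langle\varpi,\Phi|S\rangle$. By Lemma~\ref{lem: difference}(1), it remains to treat $\CT(g\circ S)$, which depends linearly on $\varpi$.

For a modular function $\sigma$ with values in $W^\vee$, put $\nabla\sigma=d\sigma+\sigma\Omega$. The second term lowers the length. By Lemma~\ref{lem: forms}(2) and descending induction on the length, $\varpi$ is a sum of forms of the following two types.
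\begin{enumerate}[(a)]
\item The form $\nabla\sigma$, with $\sigma$ rational. Then $g\circ S=\langle\sigma,\Phi|S\rangle$ up to a rational constant, and the first paragraph applies.
\item The form $\iota(\omega_f)$, with $f\in M^!_{2m+2}$ rational and $\iota:V_m\to W^\vee$ an equivariant embedding into the dual of the part of some degree $\ell$. Here $\ell+m\leq3k+1$. The invariant trilinear form
$$V_m\otimes\TT^\ell\otimes V_1\to\Q,\qquad v\otimes x\otimes z\mapsto\langle\iota(v),x(z\otimes1)\rangle,$$
defines an equivariant map $V_m\otimes\TT^\ell\to V_1^\vee\cong V_1$. So $\CT(g\circ S)$ is a rational combination of multiple modular values of weight $1+(m+1)+\ell\leq3k+3$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The coefficients}

Let $\delta=\dim_\Q\E$. We choose a basis $\xi_0,\ldots,\xi_{\delta-1}$ of $\E$ with $\xi_0=(2\pi i)^{-1}$, and extend the dual basis to $\Q$-linear maps $\lambda_s:\C\to\Q$. We put $\Xi_s=\lambda_s\Xi$ and $\Lambda_s=\Lambda(\Xi_s)$. Each entry of $\Lambda(Z)$ is a finite rational combination of coefficients of $Z$. So $\Lambda_s=\lambda_s(\Lambda)$, and Proposition~\ref{prop: entries} gives
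\begin{equation}\label{eq: decomposition}
\Lambda=\xi_0\Lambda_0+\cdots+\xi_{\delta-1}\Lambda_{\delta-1}.
\end{equation}

\begin{prop}\label{prop: height}
The entries of the matrices $\Lambda_s$ are rational numbers of absolute value at most $ce^{Cn}$. They have a common denominator at most $ce^{Ck^2n}$.
\end{prop}

\begin{proof}
The first bound is Cauchy's inequality on the circle $|q|=e^{-2\pi}$, where $j$ is bounded by an absolute constant. The entries only involve coefficients of $\Xi_s$ up to the order $q^{3n+c}$. Moreover $j$ has integer coefficients, and the frames have bounded denominators. So the second bound follows from Proposition~\ref{prop: lambda Xi}(2).
\end{proof}

\subsection{Approximation by a matrix of small rank}

\begin{prop}\label{prop: small rank}
Put $t=\lfloor N/8d\rfloor$. We can write $\Lambda=\Lambda'+\Lambda''$, where $\Lambda'$ has rank at most $N/2$ and entries bounded by $ce^{Cn}$, and $\Lambda''$ has entries bounded by $ce^{Cn}3^{-t}$.
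\end{prop}

\begin{proof}
To the column $(\beta,h)$ we attach the two scalar functions
$$\psi_1=j^h\langle w_\beta,\phi'\rangle,\qquad\psi_2=j^h\langle w_\beta,\phi'|S\rangle.$$
We apply Lemma~\ref{lem: difference}(2) to \eqref{eq: difference 1} and \eqref{eq: difference 2}, and we use \eqref{eq: rank two}. Every entry of $\Lambda$ takes the form
$$\int_i^{i+d}(\kappa_1\psi_1+\kappa_2\psi_2)\,d\tau,$$
where $\kappa_1$ and $\kappa_2$ depend only on the row and are bounded by $ce^{Cn}$.

The function $j$ is bounded by an absolute constant on the strip $\frac14\leq\mathrm{Im}\,\tau\leq2$. So $\psi_1$ and $\psi_2$ are holomorphic and bounded by $ce^{Cn}$ within distance $\frac34$ of $[i,i+d]$. We cut this segment into $2d$ pieces of length $\frac12$. On each piece we replace $\psi_1$ and $\psi_2$ by their Taylor polynomials of degree $t-1$ at the midpoint. The error is at most $ce^{Cn}3^{-t}$. The resulting matrix $\Lambda'$ depends on each column linearly through $4dt\leq N/2$ Taylor coefficients.
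\end{proof}

\subsection{The zero lemma}

\begin{thm}\label{thm: zero lemma}
Assume that $\dim P\geq\delta\dim P'$ and that $n$ is large enough. If $x_0,\ldots,x_{\delta-1}\in\Q^N$ satisfy $\sum_s\Lambda_sx_s=0$, then $x_0=0$.
\end{thm}

\begin{proof}
Suppose that $x_0\neq0$. Put
$$K_s=\sum_{\beta,h}x_{s,\beta,h}\,j^hw_\beta,\qquad F=\sum_s\langle K_s,\Xi_s\rangle\in P\otimes\OO.$$
The $K_s$ are modular functions with values in $(P')^\vee$, and $K_0\neq0$.

\smallskip
\emph{Step 1: a function with a zero of high order.} Each $F_\alpha=\langle v_\alpha,F\rangle$ is $O(q^{-n-c})$ and is killed by all the linear forms $\chi$. The forms $\chi_{\nu,l}$ show that the coefficient of $L^l$ in $F_\alpha$ is $O(q^{2n})$ for $l\geq1$. We expand the coefficient of $L^0$ as a Laurent series in $1/j$. The coefficient of $j^{-\nu}$ is $-\chi_\nu(F_\alpha)$, which vanishes for $1\leq\nu\leq2n$. So there are polynomials $Q_\alpha$ such that $F_\alpha-Q_\alpha(j)=O(q^{2n})$.

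Let $Q$ be the $\Gamma$-invariant meromorphic function with values in $P_\C$ defined by $\langle v_\alpha,Q\rangle=Q_\alpha(j)$. Let $\Theta$ be the determinant of the frame $(v_\alpha)$, which is a non-zero polynomial in $j$. By Cramer's rule,
$$G=\Theta\,I^{-1}(F-Q)\in P\otimes\OO,\qquad G=O(q^{2n-c}).$$

\smallskip
\emph{Step 2: its monodromy.} Consider the linear map
$$\ev:(P'^{\,\B})^\delta\to\OO,\qquad(y_s)\mapsto\Theta\sum_s\langle K_s,Iy_s\rangle.$$
By \eqref{eq: monodromy} we have $\ev(y)\circ\gamma=\ev(\mu(\gamma)^{-1}y)$. So its kernel is a subrepresentation, and its image $\K$ is stable under $\Gamma$. We have $\dim\K\leq\delta\dim P'\leq a$, and the elements of $\K$ are $O(q^{-n-c})$.

By Proposition~\ref{prop: lambda Xi}(1) we can write $\Xi_s|\gamma-\Xi_s=Iz_s(\gamma)$. We view $z(\gamma)=(z_s(\gamma))_s$ as an element of $P_\C\otimes(P'_\C)^\delta$. Then
\begin{equation}\label{eq: G}
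G\circ\gamma=\mu(\gamma)\big(G+(1\otimes\ev)(z(\gamma))\big).
\end{equation}

\smallskip
\emph{Step 3: the $a$ coordinates of $G$ are linearly independent modulo $\K$.} Suppose not. Then the space of linear forms $p$ on $P_\C$ with $\langle p,G\rangle\in\K$ is non-zero. By \eqref{eq: G} it is stable under $\mu$. Its annihilator is a proper subrepresentation of $P^\B$, and so lies in $P^\B_{\geq1}$ by Proposition~\ref{prop: radical}. Hence the length $0$ part of $G$ has coordinates in $\K$. We write it $(1\otimes\ev)(u)$, with $u\in V_{1,\C}\otimes(P'_\C)^\delta$.

Let $z^0$ be the component of $z(T)$ in $V_{1,\C}\otimes(P'_\C)^\delta$. The length $0$ part of \eqref{eq: G} for $\gamma=T$ says that
$$(T^{-1}\otimes\mu(T)^{-1})\,u-u-z^0\;\in\;V_{1,\C}\otimes\ker(\ev).$$
Let $y\in\ker(\ev)$ be the coefficient of $X^2$ in this element. The coefficient of $X^2$ is $T$-invariant, and $\mu(T)$ is trivial on $P'^{\,\B}/P'^{\,\B}_{\geq1}$. So $u$ does not contribute to the length $0$ part of $y$. Proposition~\ref{prop: lambda Xi}(3) and our choice of $\xi_0$ give
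$$y\equiv(2\pi i,0,\ldots,0)\pmod{(P'^{\,\B}_{\geq1})^\delta}.$$

Let $\mathfrak{r}$ be the Jacobson radical of the image of $\C[\Gamma]$ in $\mathrm{End}(P'^{\,\B})$. By Proposition~\ref{prop: radical}, the element $1$ generates $P'^{\,\B}$, and $\mathfrak{r}\,P'^{\,\B}_{\geq\ell}=P'^{\,\B}_{\geq\ell+1}$. So $\mathfrak{r}^r$ kills $P'^{\,\B}_{\geq1}$, and $\mathfrak{r}^r\cdot1=P'_{r,\C}$. It follows that
$$\ker(\ev)\supset\mathfrak{r}^ry=P'_{r,\C}\oplus0\oplus\cdots\oplus0.$$
As $I$ is the identity on $P'_r$, the function $K_0$ vanishes on $P'_r$. This means that $K_0=0$, a contradiction.

\smallskip
\emph{Step 4: the valence formula.} By \eqref{eq: G}, the span of $\K$ and of the coordinates of $G$ is stable under $\Gamma$. By Step~3 it has dimension $\rho=a+\dim\K\leq2a$, and a basis consisting of the coordinates of $G$ and a basis of $\K$. Let $H\in\OO$ be the Wronskian of this basis with respect to $D$. It is non-zero, and it transforms with weight $\rho(\rho-1)$ up to a character of $\Gamma$. The characters of $\Gamma$ have order dividing $6$, so $H^6\in M^!_{6\rho(\rho-1)}$.

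By the valence formula, the order of $H$ at $q=0$ is at most $\rho(\rho-1)/12\leq a^2/3$. On the other hand, $D$ does not decrease orders, so the order of $H$ is at least
$$a(2n-c)-(n+c)\dim\K\;\geq\;a(n-2c).$$
This is impossible for large $n$.
\end{proof}

\section{Linear independence}\label{sec: proof}

\subsection{The determinant}

\begin{thm}\label{thm: criterion}
We have $\delta\geq\min\big(\dim P/\dim P',\;b/(Ck^3)\big)$.
\end{thm}

\begin{proof}
We may assume that $\dim P\geq\delta\dim P'$, and we take $n$ large. We choose a maximal linearly independent family among the columns of $\Lambda_1,\ldots,\Lambda_{\delta-1}$, and we add to it the $N$ columns of $\Lambda_0$. By Theorem~\ref{thm: zero lemma} all these columns are linearly independent, and there are at most $\delta N$ of them. Let $\mathcal{D}\in\Q$ be a non-zero maximal minor of the matrix that they form. Proposition~\ref{prop: height} gives
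\begin{equation}\label{eq: lower}
|\mathcal{D}|\geq\big(ce^{Ck^2n}\big)^{-\delta N}.
\end{equation}

By \eqref{eq: decomposition}, each column of $2\pi i\Lambda$ differs from the same column of $\Lambda_0$ by a complex linear combination of the columns in the chosen family. So $\mathcal{D}$ does not change if we replace $\Lambda_0$ by $2\pi i\Lambda=2\pi i\Lambda'+2\pi i\Lambda''$. We expand by linearity in these $N$ columns. A term with more than $N/2$ columns from $\Lambda'$ vanishes. Every other term has at least $N/2$ columns from $\Lambda''$. Propositions~\ref{prop: height} and~\ref{prop: small rank} give
\begin{equation}\label{eq: upper}
|\mathcal{D}|\leq2^N(\delta N)!\,\big(ce^{Cn}\big)^{\delta N}\,3^{-tN/2}.
\end{equation}

We compare the logarithms of \eqref{eq: lower} and \eqref{eq: upper}, divide by $Nn$, and let $n\to\infty$ with $k$ fixed. The constants $c$ and the factorial disappear, and $t/n$ tends to $b/8d$. We obtain $b/d\leq Ck^2\delta$. The theorem follows since $d\leq Ck$.
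\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}

Lemma~\ref{lem: dimension} and \eqref{eq: b} give
$$\dim P\geq C^{-1}k^{-3}\varphi^{4k},\qquad\dim P'\leq C\varphi^{2k},\qquad b\geq C^{-1}k^{-4}\varphi^{2k}.$$
Theorem~\ref{thm: criterion} then gives $\delta\geq C^{-1}k^{-7}\varphi^{2k}$. By the definition of $\E$ we have $\delta\leq Ck\dim_\Q\M_{3k+3}$. Therefore
$$\dim_\Q\M_{3k+3}\geq C^{-1}k^{-8}\varphi^{2k}\qquad(k\geq4).$$
The spaces $\M_k$ are non-zero and increase with $k$, so the theorem follows.\qed

\subsection{Proof of Corollary~\ref{coro: main}}

By \eqref{eq: upper bound}, the space $R_k\cdot\mathcal{Z}_{\leq1.14\,k}$ has dimension at most $\theta^{1.14\,k}e^{o(k)}$. We conclude by Theorem~\ref{thm: main} and the inequalities
$$1.14\log\theta<0.3206<0.3208<\tfrac23\log\varphi.\qed$$

\begin{rem}
Let us justify the example given after Corollary~\ref{coro: main}. Choose a rational basis of the cusp forms of each weight $w$. Give the weight $w$ to their periods and quasi-periods, the weight $w+s$ to their $L$-values at $s$, and the weight $1$ to $(2\pi i)^{\pm1}$. The number of generators of a given weight grows polynomially. The generating series of the monomials therefore converges in the open unit disc, and there are $e^{o(k)}$ monomials of weight $O(k)$.
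\end{rem}

\end{document}
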